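\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\bc}{bc}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title{\bf Subspaces and quotients without good bases: adding spikes to a sliced ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite-dimensional normed spaces are considered, together with the problem of finding a good basis after passing either to a subspace or to a quotient. By a theorem of Figiel, Lindenstrauss and Milman, one of these two operations always produces an almost Euclidean space of dimension $c\sqrt n$ from a space of dimension $n$. We show that this cannot be improved even if the resulting space is only required to have a bounded basis constant. More precisely, we construct a space in which, for all $k$, every $k$-dimensional subspace and every $k$-dimensional quotient has basis constant at least $c\sqrt k/n^{1/4}$. This order is optimal for $\sqrt n\le k\le(1/2-\eps)n$, whereas for $k\ge(1/2+\eps)n$ the optimal order is $\sqrt n$. When only subspaces are allowed, the lower bound improves to $ck/\sqrt n$. In particular, some $n$-dimensional spaces contain no basic sequence with bounded constant of length much larger than $\sqrt n$. None of the estimates involves a logarithmic factor.
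\end{abstract}

\section{Introduction}

\subsection{Bases in subspaces and quotients of a normed space}

A recurring theme of the local theory of Banach spaces is that an arbitrary space becomes more regular once some of its dimensions are given up. One of the weakest forms of regularity is to have a good basis. The \emph{basis constant} $\bc(Y)$ of a $k$-dimensional real normed space $Y$ is the infimum of all $\lambda$ for which $Y$ has a basis $y_1,\ldots,y_k$ with
\[
\Big\lVert\sum_{i\le j}a_iy_i\Big\rVert\le\lambda\,\Big\lVert\sum_{i\le k}a_iy_i\Big\rVert
\qquad\text{for all } a\in\R^k \text{ and } j\le k .
\]
Writing $d$ for the Banach--Mazur distance, duality and John's theorem give
\begin{equation}\label{trivial}
1\le\bc(Y)=\bc(Y^*)\le d(Y,\ell_2^k)\le\sqrt k .
\end{equation}
Basis constants are unbounded \citep{gluskin1981b,szarek1983}, and \citet{szarek1983} showed that the order $\sqrt k$ is attained.

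If a subspace and then a quotient may be taken, every $n$-dimensional space $X$ can be made uniformly isomorphic to a Euclidean space while keeping any fixed proportion less than one of its dimension \citep{milman1985}. If a single operation is allowed, one still obtains an almost Euclidean space of dimension $c\sqrt n$, provided the operation is chosen according to $X$ \citep{figiel1977}. \citet{milman1987} asked how much regularity a single operation yields in larger dimensions. His questions were about cotype and related properties. For bases, the corresponding problem is to determine
\[
b(n,k):=\sup_{\dim X=n}\ \inf\{\bc(Y)\mid Y \text{ is a $k$-dimensional subspace or quotient of } X\}.
\]
The standard examples do not answer it. The space $\ell_\infty^m(\ell_1^m)$ has no large Euclidean subspace or quotient, but it has an unconditional basis. The random quotients of $\ell_1^{Cn}$ used by Gluskin and Szarek have no good basis, but their volume ratio is bounded, so they have nearly Euclidean subspaces of almost full dimension. To our knowledge it was open even whether $b(n,\lfloor n/4\rfloor)$ is bounded.

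\subsection{Our approach and contribution}

We prove that for every $\eps\in(0,1/2)$, up to factors depending only on $\eps$,
\begin{equation}\label{answer}
b(n,k)\asymp
\begin{cases}
1 & \text{if } k\le\sqrt n,\\
\sqrt k/n^{1/4} & \text{if } \sqrt n\le k\le(1/2-\eps)n,\\
\sqrt n & \text{if } (1/2+\eps)n\le k\le n.
\end{cases}
\end{equation}
The upper bounds hold for the Euclidean distance. In the worst case, therefore, a good basis is no easier to find than a Euclidean structure.

The lower bounds are the main contribution. Below $n/2$ they come from a stronger property. For $1\le k\le n/2$ let
\[
\Delta_k(X):=\inf\left\{\norm{P}\ \middle|\
\begin{array}{l}
P \text{ is a projection defined on a subspace of } X,\\
\dim\ker P=\operatorname{rank}P=k
\end{array}\right\}.
\]
Any two $k$-dimensional subspaces $Y_1,Y_2$ of $X$ contain vectors $y_1,y_2$ with $\norm{y_2}=1$ and $\norm{y_1-y_2}\le1/\Delta_k(X)$. A large value of $\Delta_k(X)$ is thus a finite-dimensional form of hereditary indecomposability \citep{gowers1993}. Cutting a basis in the middle shows that
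\begin{equation}\label{bcDelta}
\bc(Y)\ge\Delta_{\lfloor k/2\rfloor}(X)\qquad\text{for every subspace } Y\subset X \text{ of dimension } k\ge2 .
\end{equation}

Our space is obtained by slicing the Euclidean ball with $O(n)$ random slabs of width of order $n^{-1/4}$ and then attaching $O(n)$ random spikes of length of order $n^{1/4}$. The slabs make $\Delta_k(X)$ large. Duality turns spikes into slabs, so the spikes make $\Delta_k(X^*)$ large.

Two points require care. The first is that the estimate must hold for all subspaces at once, down to dimension $\sqrt n$. We lift a projection to a matrix whose rows are bounded in $\ell_1$, and we round each column of this matrix on its own grid, adapted to the subspace. The second is that the spikes must stay inside the slabs, which for independent Gaussian choices costs a logarithm. We draw the spikes from a Gaussian law damped by a cosine weight on each slab, and we check that the damping leaves enough variance in every direction.

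\subsection{Related work}

Random spaces, and the method of balancing a small probability against the size of a net of operators, are due to \citet{gluskin1981a}. See \citet{mankiewicz2003} and \citet{lassak2026} for surveys.

The closest earlier results treat one operation at a time. \citet{figiel1980} found $n$-dimensional subspaces of $\ell_\infty^{Cn}$ all of whose $k$-dimensional subspaces have Gordon--Lewis constant, and hence unconditional basis constant, at least $ck/\sqrt n$. Corollary~\ref{cor:lower}(ii) gives the same bound for arbitrary bases. \citet{mankiewicz1996} studied basis constants of subspaces of fixed proportional dimension, in connection with weak cotype~2. \citet{szarek2004} answered several of Milman's questions by constructing spaces all of whose large subspaces, or all of whose large quotients, contain a prescribed space of much smaller dimension. Containing such a space does not by itself force a large basis constant. Our lower bounds cover both operations in a single space, and they are nontrivial as soon as $k\ge C\sqrt n$.

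The rounding in Appendix~\ref{app:random} is a weighted form of Maurey's empirical method \citep{pisier1981}. The squared cosine is the classical density of least Fisher information on an interval; see \citet{bickel1981}. The upper bound in Section~\ref{sec:upper} uses only known ideas, namely the duality argument of \citet{figiel1977}, Milman's distance lemma and truncated mean widths. The last two are presented in \citet{artstein2015}. We include its proof because we need the whole range of $k$ without logarithms.

\subsection{Organization of the paper}

The space is defined in Section~\ref{sec:space} in terms of two matrices, which are chosen in Section~\ref{sec:select}. Section~\ref{sec:theory} contains the lower bounds on $\Delta_k$ (Section~\ref{sec:lower}), the matching upper bound (Section~\ref{sec:upper}) and the case $k>n/2$ (Section~\ref{sec:half}). Section~\ref{sec:discussion} says what is left open. The two longer proofs are in the appendices.

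\vspace{1em}
\textbf{Notation:} The Euclidean norm is $\abs{\cdot}$, and $P_Y$ is the orthogonal projection onto a subspace $Y\subset\R^n$. The dual of a norm $\norm{\cdot}$ on $\R^n$ is $\norm{\cdot}_*$. For a matrix $A$, the Euclidean operator norm is $\norm{A}_\op$, the Frobenius norm is $\norm{A}_F$, and $\norm{A}_{\infty\to\infty}$ is the largest $\ell_1$-norm of a row. Quotients of $X$ are duals of subspaces of $X^*$, so by~(\ref{trivial}) the infimum defining $b(n,k)$ may be taken over the subspaces of $X$ and of $X^*$.

\section{The spiked space}\label{sec:space}

Let $\Phi,\Psi\in\R^{p\times n}$ have rows $\phi_i$ and $\psi_j$. The rows of $\Phi$ will be normal to the slabs, and those of $\Psi$ will give the spikes. We require
\begin{equation}\label{incoherence}
\abs{\ip{\phi_i}{\psi_j}}\le n^{-1/2}\qquad\text{for all } i,j .
\end{equation}

\begin{defn}\label{def:space}
Let $R=n^{1/4}$. The \emph{spiked space} $X(\Phi,\Psi)$ is $\R^n$ with unit ball
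\[
\conv\big(K\cup\{\pm R\psi_1,\ldots,\pm R\psi_p\}\big),
\quad\text{where } K=\{x\mid \abs{x}\le1,\ R\norm{\Phi x}_\infty\le1\}.
\]
\end{defn}

The definition is not symmetric in $\Phi$ and $\Psi$, but the only information about it that we use is.

\begin{lemma}\label{lem:sandwich}
Under~(\ref{incoherence}), the norm of $X(\Phi,\Psi)$ and its dual satisfy, for all $x\in\R^n$,
\begin{align}
R\norm{\Phi x}_\infty&\le\norm{x}\le\max\{\abs{x},R\norm{\Phi x}_\infty\},\label{sandwich}\\
R\norm{\Psi x}_\infty&\le\norm{x}_*\le\max\{\abs{x},R\norm{\Psi x}_\infty\}.\label{sandwichdual}
\end{align}
\end{lemma}

\begin{proof}
The inequality $R\norm{\Phi x}_\infty\le1$ holds on $K$, and by~(\ref{incoherence}) it holds at the points $\pm R\psi_j$. Hence it holds on the unit ball, which is the left side of~(\ref{sandwich}). The right side says that the unit ball contains $K$. Finally, $\norm{x}_*$ is the larger of $R\norm{\Psi x}_\infty$ and $\sup_{y\in K}\ip{x}{y}$, and this supremum is at most $\abs{x}$.
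\end{proof}

\section{Selecting the two matrices}\label{sec:select}

\subsection{The no-splitting property}

We ask that the identity of $\R^p$ cannot be split into a few matrices, bounded on $\ell_\infty^p$, each of which nearly vanishes on a large subspace of the range of $\Phi$.

\begin{defn}\label{def:NS}
Let $L\ge2$ be an integer and let $\delta>0$. A matrix $\Phi\in\R^{p\times n}$ of rank $n$ with $\norm{\Phi}_\op\le1$ has the \emph{$(L,\delta)$-no-splitting property} if the following holds. For every integer $k\in[\sqrt n,n]$, all $k$-dimensional subspaces $Y_1,\ldots,Y_L\subset\R^n$ and all $A_1,\ldots,A_L\in\R^{p\times p}$ with
\begin{equation}\label{splitting}
A_1+\cdots+A_L=I,\qquad \norm{A_l}_{\infty\to\infty}\le\frac{\delta k}{\sqrt n}\quad\text{for } l<L,
\end{equation}
one has $\max_{l\le L}\norm{A_l\Phi P_{Y_l}}_F>\delta\sqrt k$.
\end{defn}

Because of~(\ref{incoherence}), this property will be needed for a matrix that is not Gaussian. Call a probability measure on $\R^n$ \emph{admissible} if it is centered, its covariance matrix is at least $I/2$, and its density has the form $e^{-\abs{x}^2/2}h(x)$ with $h$ log-concave. The standard Gaussian measure is admissible.

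\begin{theorem}\label{thm:random}
Let $L\ge2$, $\delta_L=10^{-12}L^{-6}$ and $p=200Ln$. Let $\Gamma\in\R^{p\times n}$ have independent rows with a common admissible law. If $n$ exceeds a number depending only on $L$, then $\Gamma/(4\sqrt p)$ has the $(L,\delta_L)$-no-splitting property with probability at least $1/2$.
\end{theorem}

Theorem~\ref{thm:random} is proved in Appendix~\ref{app:random}.

\subsection{Bounded inner products based on a cosine weight}

\begin{prop}\label{prop:cosine}
Let $\Phi\in\R^{p\times n}$ have rank $n$ and $\norm{\Phi}_\op\le1$. Then the probability measure with density
\[
\rho(x)\ \propto\ e^{-\abs{x}^2/2}\prod_{i=1}^p\cos^2\Big(\frac{\ip{\phi_i}{x}}{2}\Big)\mathbf 1_{\{\abs{\ip{\phi_i}{x}}<\pi\}}
\]
is admissible.
\end{prop}

\begin{proof}
Each factor of the product is even and log-concave, so only the covariance has to be checked. Zero rows of $\Phi$ may be discarded. Let $\xi$ have density $\rho$, fix a unit vector $y$, and write $\rho=e^{-V}$ on the bounded open polytope where $\rho>0$. Both $\rho$ and its gradient vanish on the boundary of this polytope. Integration by parts therefore gives $\E[\ip{y}{\xi}\,\partial_yV(\xi)]=1$ and
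\begin{equation}\label{fisher}
\E(\partial_yV(\xi))^2=\E\,\partial_y^2V(\xi)
=1+\sum_{i=1}^p\ip{\phi_i}{y}^2\ \E\frac{1}{2\cos^2(\ip{\phi_i}{\xi}/2)} .
\end{equation}

Remove the $i$th factor from $\rho$ and push the resulting measure forward by $x\mapsto\ip{\phi_i}{x}$. By Pr\'ekopa's theorem the image has an even log-concave density $g_i$, which is nonincreasing on $[0,\pi]$. The function $\cos^2(u/2)$ is also nonincreasing on this interval, where it has mean $1/2$. Chebyshev's integral inequality yields
\[
\E\frac{1}{2\cos^2(\ip{\phi_i}{\xi}/2)}
=\frac{\int_0^\pi g_i(u)\,du}{2\int_0^\pi\cos^2(u/2)\,g_i(u)\,du}\le1 .
\]
So~(\ref{fisher}) is at most $1+\abs{\Phi y}^2\le2$, and the Cauchy--Schwarz inequality gives $1\le2\,\E\ip{y}{\xi}^2$.
\end{proof}

\begin{corollary}\label{cor:pair}
For all large $n$ and $p=400n$, there are $\Phi,\Psi\in\R^{p\times n}$ that both have the $(2,\delta_2)$-no-splitting property and satisfy~(\ref{incoherence}).
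\end{corollary}

\begin{proof}
Theorem~\ref{thm:random} with Gaussian rows provides $\Phi$. Fix this matrix and apply the theorem again, now with the law of Proposition~\ref{prop:cosine}, to obtain $\Psi$. Almost surely $\abs{\ip{\phi_i}{\psi_j}}<\pi/(4\sqrt p)\le n^{-1/2}$ for all $i,j$.
\end{proof}

\section{Theoretical results}\label{sec:theory}

\subsection{Analysis under the no-splitting property}\label{sec:lower}

The next statement is deterministic. It applies to every norm that satisfies~(\ref{sandwich}), which is why the spikes do not undo the effect of the slabs.

\begin{theorem}\label{thm:deterministic}
Let $\Phi\in\R^{p\times n}$ have the $(2,\delta)$-no-splitting property, and let $X=(\R^n,\norm{\cdot})$ satisfy~(\ref{sandwich}) for some $R>0$. Then for $\sqrt n\le k\le n/2$,
\[
\Delta_k(X)\ge\delta\min\Big\{\frac{k}{\sqrt n},\ R\sqrt{\frac kp}\Big\}.
\]
\end{theorem}

\begin{proof}
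Let $P$ be a projection on $Y=Y_1\oplus Y_2\subset X$ whose kernel $Y_1$ and range $Y_2$ have dimension $k$, and put $\lambda=\norm{P}$. By~(\ref{sandwich}), for every $i$ and every $y\in Y$,
\[
\abs{\ip{\phi_i}{Py}}\le\frac{\norm{Py}}{R}\le\lambda\norm{\Phi y}_\infty+\frac{\lambda}{R}\abs{y}.
\]
Apply the Hahn--Banach theorem to the subspace $\{(\Phi y,y)\mid y\in Y\}$ of $\R^p\times\R^n$. It gives $a_i\in\R^p$ and $b_i\in\R^n$ with $\norm{a_i}_1\le\lambda$, $\abs{b_i}\le\lambda/R$ and
\[
\ip{\phi_i}{Py}=\ip{a_i}{\Phi y}+\ip{b_i}{y}\qquad\text{for all } y\in Y.
\]
Let $A$ and $B$ be the matrices with rows $a_i$ and $b_i$. Then $A\Phi=-B$ on $Y_1$ and $(I-A)\Phi=B$ on $Y_2$, so
\[
\max\big\{\norm{A\Phi P_{Y_1}}_F,\ \norm{(I-A)\Phi P_{Y_2}}_F\big\}\le\norm{B}_F\le\frac{\lambda\sqrt p}{R}.
\]
If $\lambda\le\delta k/\sqrt n$, the pair $(A,I-A)$ satisfies~(\ref{splitting}), and the no-splitting property forces $\lambda\sqrt p/R>\delta\sqrt k$.
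\end{proof}

\begin{corollary}\label{cor:lower}
There is a universal constant $c>0$ such that the following holds for every $n$.
\begin{enumerate}
\item[(i)] Some $n$-dimensional space $X$ satisfies
\[
\min\{\Delta_k(X),\Delta_k(X^*)\}\ge c\,\frac{\sqrt k}{n^{1/4}}\qquad\text{for all } k\le n/2 .
\]
Every subspace and every quotient $Y$ of $X$ has $\bc(Y)\ge c\sqrt{\dim Y}/n^{1/4}$.
\item[(ii)] Some $n$-dimensional subspace $W$ of $\ell_\infty^{400n}$ satisfies
\[
\Delta_k(W)\ge c\,\frac{k}{\sqrt n}\qquad\text{for all } k\le n/2 .
\]
Every subspace $Y$ of $W$ has $\bc(Y)\ge c\dim Y/\sqrt n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\Delta_k\ge1$, we may assume that $n$ is large and $k\ge\sqrt n$. Take $\Phi$ and $\Psi$ from Corollary~\ref{cor:pair}.

For (i), let $X=X(\Phi,\Psi)$. By Lemma~\ref{lem:sandwich}, Theorem~\ref{thm:deterministic} applies with $R=n^{1/4}$ to $X$ and $\Phi$, and also to $X^*$ and $\Psi$. The minimum in that theorem equals $\sqrt k/(20n^{1/4})$.

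For (ii), let $W$ be $\R^n$ with the norm $R\norm{\Phi x}_\infty$. Its isometric type does not depend on $R$. As $\Phi$ is injective, (\ref{sandwich}) holds for all large $R$, and letting $R\to\infty$ gives $\Delta_k(W)\ge\delta_2k/\sqrt n$.

The statements on basis constants follow from~(\ref{trivial}) and~(\ref{bcDelta}) after decreasing $c$.
\end{proof}

In particular, every basic sequence in $W$ with constant $\lambda$ has length at most $\lambda\sqrt n/c$.

\subsection{Guarantees valid in every space}\label{sec:upper}

Corollary~\ref{cor:lower}(i) is optimal below half the dimension.

\begin{theorem}\label{thm:upper}
Let $\eps\in(0,1/2)$ and $1\le k\le(1/2-\eps)n$. For every $n$-dimensional normed space $X$, one of $X$ and $X^*$ has a $k$-dimensional subspace $Y$ with
\[
d(Y,\ell_2^k)\le18\,\eps^{-3/2}\max\Big\{1,\frac{\sqrt k}{n^{1/4}}\Big\}.
\]
\end{theorem}

Theorem~\ref{thm:upper} is proved in Appendix~\ref{app:upper}.

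\subsection{Beyond half the dimension}\label{sec:half}

The proportion $1/2$ in Theorem~\ref{thm:upper} cannot be increased. Here we use splittings into more than two parts.

\begin{prop}\label{prop:half}
For every $\eps\in(0,1/2)$ there is $c_\eps>0$ with the following property. For every $n$ there is an $n$-dimensional space all of whose subspaces and quotients of dimension at least $(1/2+\eps)n$ have basis constant at least $c_\eps\sqrt n$.
\end{prop}

\begin{proof}
We may assume that $n$ is large in terms of $\eps$. Put $L=\lceil8/\eps\rceil$ and $m=\lfloor n/2\rfloor$. By Theorem~\ref{thm:random}, some matrix $\Phi$ with $m$ columns has the $(L,\delta_L)$-no-splitting property. Let $W$ be $\R^m$ with the norm $\norm{\Phi x}_\infty$, and let
\[
X=W\oplus_2W^*\oplus_2\ell_2^{n-2m}.
\]
Since $X^*$ is isometric to $X$, only subspaces need to be considered.

Let $Y\subset X$ have dimension at least $(1/2+\eps)n$ and a basis with constant $\lambda$. The space $Z=Y\cap W$ has dimension at least $\eps n-1/2\ge\eps n/2$. Cut the basis into $L$ consecutive blocks of length at most $\lceil n/L\rceil\le\eps n/4$. Let $T_l:Z\to W$ be the projection onto the $l$th block, followed by the natural projection of $X$ onto $W$. Then $\norm{T_l}\le2\lambda$, the sum of the $T_l$ is the inclusion of $Z$ in $W$, and $\ker T_l$ contains a subspace $Y_l$ of dimension $k=\lceil\eps n/4\rceil\ge\sqrt m$.

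For $l<L$, the Hahn--Banach theorem applied to each coordinate gives a matrix $A_l$ with $\norm{A_l}_{\infty\to\infty}\le2\lambda$ and $A_l\Phi=\Phi T_l$ on $Z$. The matrix $A_L=I-\sum_{l<L}A_l$ then satisfies $A_L\Phi=\Phi T_L$ on $Z$. Thus $A_l\Phi P_{Y_l}=0$ for every $l\le L$, and~(\ref{splitting}) must fail. Hence $2\lambda>\delta_Lk/\sqrt m\ge\delta_L\eps\sqrt n/4$.
\end{proof}

\begin{corollary}
The estimate~(\ref{answer}) holds.
\end{corollary}

\begin{proof}
For $k\le(1/2-\eps)n$, combine Corollary~\ref{cor:lower}(i), Theorem~\ref{thm:upper} and~(\ref{trivial}). This includes all $k\le\sqrt n$ unless $n$ is bounded in terms of $\eps$, in which case~(\ref{trivial}) suffices. For $k\ge(1/2+\eps)n$, combine Proposition~\ref{prop:half} and~(\ref{trivial}).
\end{proof}

\section{Discussion}\label{sec:discussion}

The lower bounds in~(\ref{answer}) concern the basis constant and the upper bounds concern the Euclidean distance. The same formula therefore holds for every parameter lying between the two, such as the unconditional and the symmetric basis constants. It also shows that both operations in the quotient of subspace theorem are needed for the much weaker conclusion of having a good basis.

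Two questions are not settled here. The first is the transition at $k=(1/2+o(1))n$, where we only know that $b(n,k)$ lies between $cn^{1/4}$ and $\sqrt n$. The second concerns subspaces alone. The length $\sqrt n$ obtained from Corollary~\ref{cor:lower}(ii) is optimal among $n$-dimensional subspaces of $\ell_\infty^{Cn}$, because these contain uniformly isomorphic copies of $\ell_\infty^k$ with $k$ of order $\sqrt n$ \citep{figiel1980}. We do not prove that every $n$-dimensional space contains a basic sequence of that length with bounded constant.

\appendix

\section{Proof of Theorem~\ref{thm:random}}\label{app:random}

Throughout, $\delta=\delta_L$ and $p=200Ln$. The first lemma replaces all splittings by finitely many. The family that it provides depends neither on $\Phi$ nor on the subspaces.

\begin{lemma}\label{lem:net}
For each $1\le k\le n$ there is a family $\mathcal A_k$ of $L$-tuples of $p\times p$ matrices, each tuple summing to $I$, such that
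\[
\#\mathcal A_k\le4^p\exp\big(80L^{3/2}\sqrt\delta\,kp\big)
\]
and the following holds. Whenever $\norm{\Phi}_\op\le1$, the subspaces $Y_1,\ldots,Y_L$ have dimension $k$ and $(A_l)$ satisfies~(\ref{splitting}), some $(\tilde A_l)\in\mathcal A_k$ satisfies
\[
\norm{(\tilde A_l-A_l)\Phi P_{Y_l}}_F\le\sqrt{2L^3\delta k}\qquad\text{for all } l\le L .
\]
\end{lemma}

\begin{proof}
Put $\lambda=\delta k/\sqrt n$ and $\eta=\sqrt n/k$, so that $\lambda\eta=\delta$, and let
\[
S=2Lp\lambda/\eta=400L^2\delta k^2 .
\]
Consider positive integers $m_1,\ldots,m_p$ and integers $z_{lij}$, for $l<L$ and $i,j\le p$, such that
\[
\sum_jm_j\le2p,\qquad \sum_{l,i,j}\frac{\abs{z_{lij}}}{m_j}\le S .
\]
Each such choice defines a tuple by $(\tilde A_l)_{ij}=\eta z_{lij}/m_j$ for $l<L$ and $\tilde A_L=I-\sum_{l<L}\tilde A_l$. Let $\mathcal A_k$ consist of these tuples.

There are $\binom{2p}{p}\le4^p$ choices of $(m_j)$. For each of them and any $\theta>0$, the number of choices of $z$ is at most
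\[
e^{\theta S}\prod_{l,i,j}\sum_{z\in\mathbb Z}e^{-\theta\abs{z}/m_j}
=e^{\theta S}\prod_{l,i,j}\Big(1+\frac{2}{e^{\theta/m_j}-1}\Big)
\le\exp\Big(\theta S+\frac{4Lp^2}{\theta}\Big),
\]
because each factor is at most $e^{2m_j/\theta}$. For the best $\theta$ the exponent is $4p\sqrt{LS}=80L^{3/2}\sqrt\delta\,kp$. This proves the bound on $\#\mathcal A_k$.

Now let $\Phi$, $(Y_l)$ and $(A_l)$ be given. The numbers $w_j=\sum_{l\le L}\abs{P_{Y_l}\phi_j}^2$ satisfy $\sum_jw_j=\sum_l\norm{\Phi P_{Y_l}}_F^2\le Lk$. Choose $m_j=\lfloor pw_j/(Lk)\rfloor+1$, so that
\[
\sum_jm_j\le2p\qquad\text{and}\qquad w_j\le\frac{Lk}{p}\,m_j .
\]
For $l<L$, round each entry $a=(A_l)_{ij}$ to one of the two adjacent multiples of $\eta/m_j$, independently and without bias, and call the result $\tilde a=\eta z_{lij}/m_j$. Then $\E\abs{\tilde a}=\abs{a}$ and $\Var\tilde a\le\abs{a}\eta/m_j$. Since $\sum_{i,j}\abs{(A_l)_{ij}}\le p\lambda$, we get
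\[
\E\sum_{l,i,j}\frac{\abs{z_{lij}}}{m_j}\le\frac{Lp\lambda}{\eta}=\frac S2 .
\]
By independence, the total error $D=\sum_{l<L}\sum_{l'\le L}\norm{(\tilde A_l-A_l)\Phi P_{Y_{l'}}}_F^2$ satisfies
\[
\E D=\sum_{l<L}\sum_{i,j}w_j\Var(\tilde A_l)_{ij}\le L\cdot p\lambda\cdot\eta\,\frac{Lk}{p}=L^2\delta k .
\]
The sum of $S^{-1}\sum\abs{z_{lij}}/m_j$ and $D/(2L^2\delta k)$ thus has mean at most $1$, and for some outcome both terms are at most $1$. The corresponding tuple belongs to $\mathcal A_k$. For $l<L$ the squared error in the statement is at most $D$. For $l=L$ it is at most $LD$ by the Cauchy--Schwarz inequality, since $\tilde A_L-A_L=-\sum_{l<L}(\tilde A_l-A_l)$.
\end{proof}

The second lemma supplies the small probability. By the contraction theorem of \citet{caffarelli2000}, a probability measure with a log-concave density relative to the standard Gaussian measure is the image of that measure under a $1$-Lipschitz map. This applies to the law of $\Gamma$. Gaussian concentration and the Gaussian Poincar\'e inequality then give, for every function $f$ that is $1$-Lipschitz for the Frobenius norm and every $t>0$,
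\begin{equation}\label{concentration}
\p\big(f(\Gamma)\ge\E f(\Gamma)+t\big)\le e^{-t^2/2},\qquad\Var f(\Gamma)\le1 .
\end{equation}

\begin{lemma}\label{lem:smallball}
Let $Q$ be a fixed orthogonal projection on $\R^p$ of rank $q\ge200n$. With probability at least $3/4$,
\begin{equation}\label{singular}
\tfrac18\sqrt q\,\abs{y}\le\abs{Q\Gamma y}\le4\sqrt q\,\abs{y}\qquad\text{for all } y\in\R^n .
\end{equation}
Moreover, for every $1\le k\le n$,
\[
\p\Big(\min_{\dim Y=k}\norm{Q\Gamma P_Y}_F\le\tfrac1{32}\sqrt{kq}\Big)\le e^{-kq/2048}.
\]
\end{lemma}

\begin{proof}
For a unit vector $y$, the coordinates of $\Gamma y$ are independent and centered. Their common variance is at least $1/2$ by admissibility and at most $1$ by~(\ref{concentration}). Hence $q/2\le\E\abs{Q\Gamma y}^2\le q$, and the variance bound in~(\ref{concentration}) gives $\sqrt q/2\le\E\abs{Q\Gamma y}\le\sqrt q$. It follows that
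\[
\p(\abs{Q\Gamma y}>2\sqrt q)\le e^{-q/2},\qquad\p(\abs{Q\Gamma y}<\sqrt q/4)\le e^{-q/32}.
\]
Use the first bound on a $\frac12$-net of the unit sphere with at most $5^n$ points, and the second on a $\frac1{32}$-net with at most $65^n$ points. The total failure probability is at most $5^ne^{-q/2}+65^ne^{-q/32}\le1/4$. On the remaining event $\norm{Q\Gamma}_\op\le4\sqrt q$, and every unit vector $y$ satisfies $\abs{Q\Gamma y}\ge\sqrt q/4-4\sqrt q/32$. This is~(\ref{singular}).

The function $H(\Gamma)=\min_{\dim Y=k}\norm{Q\Gamma P_Y}_F$ is nonnegative and $1$-Lipschitz. It is at least $\sqrt{kq}/8$ when~(\ref{singular}) holds, so $\E H(\Gamma)\ge\sqrt{kq}/16$. Apply~(\ref{concentration}) to $-H$ with $t=\sqrt{kq}/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
In each tuple $(\tilde A_l)\in\mathcal A_k$, some matrix has at least $p/L$ singular values that are at least $1/L$. Otherwise every $\tilde A_l$ would have norm less than $1/L$ on a subspace of codimension less than $p/L$. These $L$ subspaces would share a nonzero vector, contradicting $\sum_l\tilde A_l=I$. We may therefore attach to each tuple an index $l_0$ and an orthogonal projection $Q$ of rank at least $p/L=200n$ such that
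\begin{equation}\label{domination}
\abs{\tilde A_{l_0}x}\ge\abs{Qx}/L\qquad\text{for all } x\in\R^p .
\end{equation}

Put $\Phi=\Gamma/(4\sqrt p)$. By~(\ref{singular}) for the identity projection, with probability at least $3/4$ the matrix $\Phi$ has rank $n$ and $\norm{\Phi}_\op\le1$. Consider also the event that
\begin{equation}\label{good}
\min_{\dim Y=k}\norm{Q\Phi P_Y}_F>\frac{\sqrt k}{128\sqrt L}
\end{equation}
for every $k\in[\sqrt n,n]$ and every projection $Q$ attached to a tuple of $\mathcal A_k$. Our choice of $\delta$ gives $80L^{3/2}\sqrt\delta\le1/(4096L)$. By Lemmas~\ref{lem:net} and~\ref{lem:smallball}, this event fails with probability at most
\[
\sum_{\sqrt n\le k\le n}\#\mathcal A_k\,e^{-kp/(2048L)}\le n\,4^p\exp\Big(-\frac{p\sqrt n}{4096L}\Big),
\]
which is below $1/4$ once $n$ is large in terms of $L$.

Suppose that both events hold and that the no-splitting property fails for some $k$, $(Y_l)$ and $(A_l)$. Let $(\tilde A_l)$ be the tuple given by Lemma~\ref{lem:net}, with attached $l_0$ and $Q$. By~(\ref{domination}),
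\[
\norm{Q\Phi P_{Y_{l_0}}}_F\le L\norm{\tilde A_{l_0}\Phi P_{Y_{l_0}}}_F
\le L\big(\delta+\sqrt{2L^3\delta}\big)\sqrt k\le\frac{\sqrt k}{128\sqrt L},
\]
which contradicts~(\ref{good}).
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

Let $G$ be a standard Gaussian vector in $\R^n$.

\begin{lemma}\label{lem:gordon}
Let $N$ be a norm on $\R^n$ with $N(x)\le r\abs{x}$ for all $x$ and $\E N(G)=r\sqrt{(1+\eps)k}$, where $\eps\in(0,1/2)$. Then $(\R^n,N)$ has a $k$-dimensional subspace at distance at most $5/\eps$ from $\ell_2^k$.
\end{lemma}

\begin{proof}
For an $n\times k$ matrix $\Lambda$ with independent standard Gaussian entries, the inequalities of \citet{gordon1985} state that
\[
\E N(G)-r\sqrt k\le\E\min_{\abs{x}=1}N(\Lambda x)\le\E\max_{\abs{x}=1}N(\Lambda x)\le\E N(G)+r\sqrt k .
\]
The ratio of the outer terms is $(\sqrt{1+\eps}+1)^2/\eps\le5/\eps$. So for some $\Lambda\ne0$ the maximum is at most $5/\eps$ times the minimum, and the range of this $\Lambda$ is the required subspace.
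\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $n<4/\eps$ the claim follows from~(\ref{trivial}), so let $n\ge4/\eps$. By John's theorem we may write $X=(\R^n,\norm{\cdot})$ with $\norm{x}\le R\abs{x}$ and $\norm{x}_*\le R\abs{x}$, where $R=n^{1/4}$. For $r,s>0$ define the norms
\[
N_r(x)=\min_u\{\norm{u}+r\abs{x-u}\},\qquad N'_s(x)=\min_v\{\norm{v}_*+s\abs{x-v}\}.
\]
Then $N_r(x)\le r\abs{x}$ and
\begin{equation}\label{truncation}
N_r(x)\le\norm{x}\le\max\{1,R/r\}\,N_r(x),
\end{equation}
and likewise for $N'_s$ and $\norm{\cdot}_*$.

Put $\kappa=(1+\eps)k$, so that $\kappa\le(1-\eps)n/2$. The function $r\mapsto\E N_r(G)/r$ is continuous, equals $\E\abs{G}\ge\sqrt{n-1}>\sqrt\kappa$ for small $r$, and tends to $0$ as $r\to\infty$. We can thus fix $r$, and in the same way $s$, such that
\[
\E N_r(G)=r\sqrt\kappa,\qquad\E N'_s(G)=s\sqrt\kappa .
\]
The Gaussian Poincar\'e inequality gives $\E N_r(G)^2\le r^2(\kappa+1)$ and $\E N'_s(G)^2\le s^2(\kappa+1)$.

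Let $u$ and $v$ attain the two minima at $x=G$. Expanding $\abs{u+v-G}^2\ge0$ yields $2\ip{u}{v}\ge\abs{G}^2-\abs{G-u}^2-\abs{G-v}^2$. Consequently
\[
N_r(G)N'_s(G)\ge\norm{u}\,\norm{v}_*\ge\ip{u}{v}
\ge\frac12\Big(\abs{G}^2-\frac{N_r(G)^2}{r^2}-\frac{N'_s(G)^2}{s^2}\Big).
\]
Taking expectations, with the Cauchy--Schwarz inequality on the left, we obtain
\[
rs(\kappa+1)\ge\frac n2-(\kappa+1)\ge\frac{\eps n}{4}.
\]
Since $\kappa+1\le3k$, one of $r$ and $s$ is at least $\sqrt{\eps n/(12k)}$. After exchanging $X$ and $X^*$ if necessary, assume that it is $r$. Then $R/r\le\sqrt{12/\eps}\,\sqrt k/n^{1/4}$. Lemma~\ref{lem:gordon} applied to $N_r$, together with~(\ref{truncation}), gives a $k$-dimensional subspace $Y\subset X$ with
\[
d(Y,\ell_2^k)\le\frac5\eps\max\Big\{1,\frac Rr\Big\}\le18\,\eps^{-3/2}\max\Big\{1,\frac{\sqrt k}{n^{1/4}}\Big\}.\qedhere
\]
\end{proof}

\end{document}
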